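\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\SL}{\mathrm{SL}}

\title[Cyclic towers]{Cyclic towers for 3-manifolds\\ and their virtual representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A cyclic tower is built by passing repeatedly to a compact part of an infinite cyclic cover. We consider towers in which the proportion of discarded simplices tends to zero.

For every non-split link exterior, and every orientable irreducible compact 3-manifold with first Betti number one, we construct such towers that factor through graphs and lift to any prescribed finite cover.

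It follows that every knot group has sofic approximations by finite $p$-groups, for each prime $p$. It also follows that virtual $\SL(r,\C)$-representations of a knot group extend over any ribbon concordance above the knot, after passing to a tower.
\end{abstract}
\maketitle

\section{Introduction}

Derbez, Liu and Wang \cite{DLW} compute the volume of Seifert representations of graph manifolds, and realize the generic values of their formula on finite covers. The passage to a finite cover is typical of the subject, see also \cite{DLSW}. Such virtual representations suit the study of mapping degrees, because covers and representations both pull back. They are much harder to push forward, for example into a homology cobordism. Homology controls cyclic covers, and iterated cyclic covers may see very little of a $3$--manifold. We show that they see every finite cover, provided that an arbitrarily small proportion of the cover may be discarded along the way.

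The closest earlier result is Agol's criterion \cite{Agol}. It simplifies a sutured hierarchy along a tower of abelian covers, assuming that the fundamental group is RFRS. For hyperbolic manifolds this holds virtually \cite{AgolVH,Wise}, but the finite cover in question need not be solvable. Friedl and L\"uck \cite{FL} obtained inequalities for the Thurston norm under epimorphisms from another residual hypothesis. S\'anchez-Peralta \cite{SP} recently removed that hypothesis by proving that locally indicable $3$--manifold groups are Lewin groups. That theorem concerns ranks of matrices, whereas we construct covers. We use no residual property of $3$--manifold groups, and neither geometrization nor cube complexes.

\subsection{Summary of results}
A \emph{cyclic step} of degree $m$ replaces a space by a compact part of $m$ consecutive sheets of an infinite cyclic cover. A \emph{tower} is a composition of steps, and its degree $d$ is the product of their degrees. A sequence of towers is \emph{F\o lner} if every closed simplex of the base has $(1-o(1))d$ lifts to the top.

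\begin{example}\label{example}
Let $N$ be the exterior of a nontrivial knot with Alexander polynomial $1$, such as an untwisted Whitehead double. The commutator subgroup of $\pi_1(N)$ is perfect and nontrivial. Its loops therefore lift to closed loops in every iterated cyclic cover, and every solvable quotient of $\pi_1(N)$ is cyclic.
\end{example}

For this manifold, and for every other knot exterior, we prove the following.
\begin{itemize}
\item \emph{Approximate freeness}. There is a F\o lner sequence of towers $N'\to N$ that factor, up to homotopy, through graphs.
\item \emph{Cofinality}. The towers can be chosen to lift to any given finite cover. Their tops thus carry any given virtual representation.
\item \emph{Approximation by $p$--groups}. For each prime $p$, the group $\pi_1(N)$ has a sofic approximation by finite $p$--groups.
\item \emph{Extension}. Any virtual $\SL(r,\C)$--representation extends, on a F\o lner sequence of towers, over any complex $X\supset N$ obtained by attaching $1$--cells and $2$--cells with $H_2(X,N;\Q)=0$.
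\end{itemize}
The first two statements form Theorem \ref{main}, and the others are Theorems \ref{sofic} and \ref{reps}. They also hold for non-split link exteriors, and for closed orientable irreducible $3$--manifolds with $b_1=1$. The last statement is a substitute, for a noncompact group, for the theorem of Gerstenhaber and Rothaus \cite{GR}.

Some hypothesis on homology is needed, since a nontrivial finitely generated perfect group cannot be approximated by finite solvable groups \cite{NST}. The results fall short in two respects. We do not reach all irreducible manifolds with $b_1>0$. We also do not obtain the extension statement for $\SL(2,\R)$, so the questions of \cite{DLW} about the Seifert volume itself are not answered here.

\subsection{Ingredients of proofs}
Towers go back to Papakyriakopoulos, and towers of infinite cyclic covers to Howie \cite{Howie}. Following Gabai \cite{Gabai} and Agol \cite{Agol}, we simplify a sutured piece whenever a cohomology class of the ambient space is nonzero on it. We call such a piece \emph{visible}. The complexity we use is due to Juh\'asz \cite{Juh10}.

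The difficulty is that pieces may be invisible, as they are in Example \ref{example}. Suppose that an invisible piece is attached along $k$ surfaces. An Euler characteristic count produces a nonzero determinant of degree less than $k$ in $k$ variables. It therefore stays nonzero when some of the variables are set to zero. This selects a new infinite cyclic cover, in which each copy of the piece is attached to its predecessors without creating relative second homology. Towers over the predecessors then extend, and they eventually make almost every lift of the piece visible.

A second observation is that any finite cover of a graph, solvable or not, is trivialized by a F\o lner sequence of towers.

\subsection{Organization}
Sections \ref{Sec-towers} and \ref{Sec-sutured} treat towers and sutured manifolds. The main theorem is stated in Section \ref{Sec-statement} and proved in Sections \ref{Sec-reduction}--\ref{Sec-proof}. Sections \ref{Sec-sofic} and \ref{Sec-reps} contain the applications.

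\section{Cyclic towers}\label{Sec-towers}

Polyhedra may be disconnected, and are compact unless they are infinite covers. Maps between them are piecewise linear. Homology has rational coefficients unless others are shown.

\subsection{Counting lifts}

\begin{definition}
For a map $h\colon Y\to\R/\Z$, put
$$Y^h=\{(y,s)\in Y\times\R\colon h(y)=s\bmod\Z\}.$$
A \emph{cyclic step} of degree $m$ is the projection to $Y$ of a compact subpolyhedron of $Y^h\cap\{0<s<m\}$. A \emph{tower} is a composition $Y_n\to\cdots\to Y_0=Y$ of steps. Its \emph{top} is $Y_n$, and its \emph{degree} $d$ is the product of the degrees of the steps.
\end{definition}

Let $c$ be a map from a connected polyhedron to $Y$. Two lifts of $c$ that agree at a point coincide, so there are at most $d$ lifts. Write $\lambda(c)$ for their number divided by $d$. A sequence of towers is \emph{F\o lner} if $\lambda(c)\to1$ for every map $c$ of a closed simplex to $Y$. Given a triangulation of $Y$, the \emph{defect} of a tower is
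$$\epsilon(Y_n)=\sum_\sigma(1-\lambda(\sigma)),$$
the sum being over the closed simplices of $Y$.

\begin{lemma}
A sequence of towers is F\o lner if and only if its defects $\epsilon$ tend to $0$.
\end{lemma}

\begin{proof}
Only sufficiency needs proof. Subdivide the domain of $c$ so that each simplex $\tau$ maps into a simplex of $Y$. For a vertex $x$ of $\tau$, there are at least $(1-\epsilon)d$ points above $c(x)$, and all but at most $\epsilon d$ of them lie on a lift of $c|\tau$. So a fixed edge path lifts from all but $O(\epsilon d)$ initial points. A fixed edge loop contracts across finitely many triangles, so all but $O(\epsilon d)$ of its lifts close up. Apply this to the paths in a spanning tree and to the loops formed by the other edges. For all but $O(\epsilon d)$ initial points, the lifts of the simplices exist and fit together.
\end{proof}

The pull-back of a tower along a map $X\to Y$ is a tower of the same degree, and F\o lner sequences pull back to F\o lner sequences. If each top in a F\o lner sequence has a F\o lner sequence of its own, a diagonal sequence of compositions is F\o lner.

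\subsection{Extension of towers}

We use the following standard fact repeatedly.

\begin{lemma}\label{injective}
Let $(X,Z)$ be a finite relative cell complex of dimension at most $2$, with $H_2(X,Z;\F)=0$ for a field $\F$. Then the relative boundary map $\partial_2$ of any infinite cyclic cover is injective over $\F$. In particular, if $\dim X\leq2$ and $H_2(X)=0$, then $H_2$ vanishes on every level of every tower over $X$.
\end{lemma}

\begin{proof}
The boundary matrix over $\F[t^{\pm1}]$ is injective at $t=1$, so one of its maximal minors is nonzero. Injectivity passes to subcomplexes.
\end{proof}

Consider a tower $X_n\to\cdots\to X_0=X$ defined by maps $h_j\colon X_j\to\R/\Z$. Let $d_j$ be the degree of $X_j\to X$, and let $\lambda_j$ be its normalized count of lifts. For a connected subcomplex $C$ of $X$, call a lift of $C$ to $X_j$ \emph{essential} if $h_j$ is not null-homotopic on it. Let $v_j(C)$ be the number of essential lifts divided by $d_j$.

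\begin{proposition}\label{extension}
Let $X$ be a simplicial complex with $\nu$ simplices. Let $Z$ be a subcomplex that contains all simplices of dimension greater than $2$, with $H_2(X,Z)=0$. For any tower $Y_n\to Z$ and any $\delta>0$, there is a tower $X_n\to X$ with the following properties.
\begin{enumerate}
\item The preimage $Z_n$ of $Z$ is a disjoint union of copies of $Y_n$, and $X_n$ is obtained from $Z_n$ by attaching lifts of simplices. If $H_2(X,Z;\F)=0$, then $H_2(X_n,Z_n;\F)=0$.
\item $\epsilon(X_n)\leq\nu\,(\epsilon(Y_n)+\delta)$.
\item For every connected subcomplex $C$ of $X$,
$$\sum_{j<n}v_j(C)\geq1-\lambda_n(C)-\epsilon(X_n)-\delta.$$
\end{enumerate}
The degrees of the steps may be taken to be powers of any given prime.
\end{proposition}

\begin{proof}
Suppose that $(X_j,Z_j)$ has been constructed and satisfies (1). Let the step $Y_{j+1}\to Y_j$ have defining map $g$ and degree $m$. Regard $g$ as a map on $Z_j$. Since $H^2(X_j,Z_j)=0$, a positive multiple $ag$ extends to a map $h_j\colon X_j\to\R/\Z$. Over each copy of $Y_j$, the maps
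$$(y,s)\mapsto(y,\,as+i+aml),\qquad 0\leq i<a,\quad l\in\Z,$$
embed pairwise disjoint copies of $Y_{j+1}$ in $X_j^{h_j}$. For large $M$, there are $M/m+O(1)$ of them in the slab $0<s<M$. Let $Z_{j+1}$ be the union of all these. In order of dimension, add each lift of a cell of $(X_j,Z_j)$ that lies in the slab and whose boundary is already present. This defines a step $X_{j+1}\to X_j$ of degree $M$. Property (1) persists by Lemma \ref{injective}.

An inessential lift of $C$ to $X_j$ has $M-O(1)$ lifts in the slab. Such a lift fails to lie in $X_{j+1}$ only if one of its simplices does. A simplex $\tau$ has at most $d_{j+1}\lambda_j(\tau)$ lifts in the slab, and $d_{j+1}\lambda_{j+1}(\tau)$ of them lie in $X_{j+1}$. Distinct lifts of $C$ are disjoint. Therefore
\begin{equation}\label{count}
\lambda_{j+1}(C)\geq\lambda_j(C)-v_j(C)-\sum_{\tau\subset C}\bigl(\lambda_j(\tau)-\lambda_{j+1}(\tau)\bigr)-O(1/M).
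\end{equation}
The implied constants are fixed before $M$ is chosen. So we can make the total error as small as we like, also with prime power values of $M$. Summing \eqref{count} over $j$ gives (3).

If $C$ is a simplex, then $v_j(C)=0$. By construction, the sum in \eqref{count} may then be restricted to the faces $\tau$ that lie in $Z$. For those faces, $\lambda_n(\tau)$ is arbitrarily close to its value for $Y_n$. Summing over $j$ gives $1-\lambda_n(C)\leq\epsilon(Y_n)+\delta$, and (2) follows.
\end{proof}

\subsection{Approximate freeness}

Fix a group $G$. A polyhedron \emph{over $G$} is one with a continuous map to $BG$.

\begin{definition}
A polyhedron over $G$ is \emph{approximately free} if it has a F\o lner sequence of towers such that, on each component of each top, the homomorphism $\pi_1\to G$ factors through a free group.
\end{definition}

The condition on a top says that its map to $BG$ factors through a finite graph up to homotopy. It is unaffected by replacing $G$ with a larger group, since subgroups of free groups are free.

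\begin{lemma}\label{closure}
A polyhedron $X$ over $G$ is approximately free in each of the following cases.
\begin{enumerate}
\item It maps to an approximately free polyhedron, compatibly up to homotopy with the maps to $BG$.
\item It has a F\o lner sequence of towers with approximately free tops.
\item It is a disjoint union of two approximately free polyhedra.
\item It is obtained from an approximately free polyhedron by attaching cells of dimension at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use pull-backs for (1) and compositions for (2). For (3), build the towers over one part and then over the other, using the constant map $1/2$ on the idle part. Case (4) follows from Proposition \ref{extension}.
\end{proof}

\begin{lemma}\label{graph}
A principal bundle with finite structure group $Q$ over a finite graph becomes trivial on the tops of some F\o lner sequence of towers.
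\end{lemma}

\begin{proof}
Orient the edges and describe the bundle by labels in $Q$. Let $q$ be a most frequent label other than $1$. Define $h$ to wind once along each edge labeled $q$, and to equal $1/2$ at the vertices and on all other edges. Take the step of degree $m$ given by $1/2\leq s\leq m-1/2$.

Change the trivialization by $q^i$ at each vertex of height $i+1/2$. A lift of an edge labeled $q$ acquires the label $q^iq\,q^{-i-1}=1$. All other labels are conjugated. The number of nontrivial labels, divided by the degree, is thus multiplied by at most $1-1/|Q|$.

Perform $n$ such steps with $m=n^2$, and then delete the interiors of the edges whose labels are still nontrivial. The defect tends to $0$ as $n\to\infty$.
\end{proof}

\begin{lemma}\label{unwrap}
Let $X$ be approximately free over $G$. Fix a finite cover of $BG$, and finitely many loops in $X$ that are nontrivial in $G$. The towers in the definition can be chosen so that their tops lift to this cover, and none of the loops has a closed lift.
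\end{lemma}

\begin{proof}
Take a top $X'$ whose map to $BG$ factors through a finite graph $\Delta$. The closed lifts of the given loops are finite in number, and they map to essential loops of $\Delta$. Free groups are residually finite. So there is a principal bundle over $\Delta$, with finite structure group, that has nontrivial holonomy along all these loops and whose total space lifts to the given cover. Apply Lemma \ref{graph} to this bundle and pull the towers back to $X'$. A diagonal sequence has the required properties.
\end{proof}

\section{Topology of sutured manifolds}\label{Sec-sutured}

We follow the terminology of \cite{Gabai,Juh08,Juh10}. The boundary of a balanced sutured manifold $\Gamma$ consists of annular sutures and two surfaces $R_\pm(\Gamma)$ without closed components. If $\Gamma$ is taut, it is irreducible and $R_\pm$ are incompressible. Each component then satisfies $\chi(\Gamma)=\chi(R_+)$, and $R_+$ contains a disk component only when that component of $\Gamma$ is a product ball. The pair $(\Gamma,R_+)$ has the homotopy type of a $2$--complex with a subgraph.

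Decomposing along an oriented surface $S$ gives a sutured manifold $\Gamma'$ whose boundary contains two copies $S_\pm$ of $S$. Up to collars,
\begin{equation}\label{newR}
R_\pm(\Gamma')=(R_\pm(\Gamma)\cap\Gamma')\cup S_\pm.
\end{equation}
We need only one property of a \emph{groomed} surface $S$. In each component $V$ of $R_\pm(\Gamma)$, the closed curves of $S\cap V$ are nonseparating, parallel and coherently oriented.

A sutured manifold is \emph{reduced} if every incompressible product annulus is parallel to a suture. It is \emph{horizontally prime} if every horizontal surface is parallel to $R_+$ or $R_-$. Let $c(\Gamma)$ be the rank of sutured Floer homology. It is multiplicative under disjoint union. For taut balanced manifolds it is positive, and it equals $1$ only for products \cite[Theorems 1.4 and 9.7]{Juh08}.

\begin{theorem}[Juh\'asz]\label{Juhasz}
Let $\Gamma$ be connected, taut and balanced, with $H_2(\Gamma)=0$.
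\begin{enumerate}
\item Some family of disjoint incompressible product annuli decomposes $\Gamma$ into a reduced taut balanced $\Gamma'$ with $c(\Gamma')\leq c(\Gamma)$.
\item If $\Gamma$ is not horizontally prime, a horizontal surface divides it into two taut balanced manifolds, each with smaller $c$.
\item Suppose that $\Gamma$ is reduced, horizontally prime, and not a product. Then each nonzero class in $H_2(\Gamma,\partial\Gamma;\Z)$ is represented by a groomed surface without closed components, which decomposes $\Gamma$ into a taut balanced $\Gamma'$ with $c(\Gamma')<c(\Gamma)$.
\end{enumerate}
\end{theorem}

For (1) and (2), see \cite[Section 8]{Juh08} and \cite[Section 2]{Juh10}. Statement (3) combines Theorem 3 and Corollary 4.15 of \cite{Juh10}. Indeed, the sutured Floer polytope has full dimension, so a nonzero class and its negative select disjoint faces. Each face carries the Floer homology of a taut decomposition, which has positive rank.

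\section{Cyclic towers for 3-manifolds: the statement}\label{Sec-statement}

\begin{theorem}\label{main}
Let $N$ be a compact, connected, orientable, irreducible $3$--manifold. Assume one of the following.
\begin{enumerate}
\item The boundary of $N$ is nonempty, and every closed connected orientable surface in $N$ separates.
\item Every closed connected orientable surface in some connected infinite cyclic cover of $N$ separates.
\end{enumerate}
Then $N$ is approximately free over $\pi_1(N)$. The towers can be chosen to lift to any given finite cover of $N$, and to admit no closed lift of any of finitely many given essential loops.
\end{theorem}

Condition (1) holds for irreducible link exteriors in rational homology spheres. Condition (2) holds if the cover has finite first Betti number, since the translates of a nonseparating closed surface would give infinitely many independent classes. In particular it holds when $b_1(N)=1$, by \cite{Milnor}.

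\subsection{Outline of the proof}
We build compact parts of an infinite cyclic cover one piece at a time, and show that each addition preserves approximate freeness.

\begin{definition}
Let $(\Gamma,R)$ be a polyhedral pair over $G$. An \emph{attachment} of the pair is a polyhedron $X=Z\cup\Gamma$ over $G$, with $Z\cap\Gamma=R$, such that:
\begin{itemize}
\item $Z$ is approximately free and has the homotopy type of a $2$--complex;
\item $H_2(X)=0$.
\end{itemize}
The attachment is \emph{visible} if $H_1(\Gamma)\to H_1(X)$ is nonzero. The pair is \emph{absorbable} if all its attachments are approximately free.
\end{definition}

Using mapping cylinders and Lemma \ref{closure}(1), we may replace $(\Gamma,R)$ by a homotopy equivalent pair. When $R$ is a graph or a surface without closed components, we may also assume $\dim Z\leq2$.

Section \ref{Sec-reduction} shows that, for a suitable class of pairs, only visible attachments need to be checked. Section \ref{Sec-visible} checks them for surfaces and for taut sutured manifolds.

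\section{Reduction to the visible case}\label{Sec-reduction}

\begin{theorem}\label{reduction}
Let $\Gamma$ be a connected finite $2$--complex over $G$, and let $R$ be a nonempty subgraph. Suppose that $\chi(\Gamma)\leq\chi(R)$, and that every component of $R$ contains a loop that is nontrivial in $G$. If all visible attachments of $(\Gamma,R)$ are approximately free, then $(\Gamma,R)$ is absorbable.
\end{theorem}

We keep these hypotheses throughout the section. All attachments are taken to have dimension at most $2$.

\subsection{Attachments with an independent part}

\begin{lemma}\label{independent}
Let $X=Z\cup\Gamma$ be an attachment. Suppose that a subpolyhedron $A\subset Z$ contains a component of $R$, and that $H_2(X,A)=0$. Then $X$ is approximately free.
\end{lemma}

\begin{proof}
Choose a loop in $A\cap R$ that is nontrivial in $G$. The polyhedron $A$ is approximately free, since it lies in $Z$. By Lemma \ref{unwrap}, it has a F\o lner sequence of towers in which this loop has no closed lift. Extend these towers over $X$ by Proposition \ref{extension}, with $\delta\to0$. We obtain a F\o lner sequence of towers $X_n\to\cdots\to X_0=X$ with $\lambda_n(\Gamma)=0$. Hence
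\begin{equation}\label{most}
\sum_{j<n}v_j(\Gamma)\geq1-o(1).
\end{equation}

Define $B_j\subset X_j$ inductively, starting with $B_0=Z$. Let $B_j^+$ be the union of $B_j$ and the essential lifts of $\Gamma$ to $X_j$. Let $B_{j+1}$ be the preimage of $B_j^+$ in $X_{j+1}$.

A lift of $\Gamma$ to $X_j$ projects to an inessential lift at every earlier level, and distinct lifts are disjoint. So each lift of $\Gamma$ to $X_j$ meets $B_j$ exactly in its copy of $R$. By Lemma \ref{injective}, all subpolyhedra of $X_j$ have $H_2=0$.

Suppose that $B_j$ is approximately free. Adding the essential lifts one at a time is then a sequence of visible attachments, because $h_j$ is nonzero on the first homology of each. Thus $B_j^+$ is approximately free, and so is $B_{j+1}$, which maps to it. By induction $B_n$ is approximately free.

It remains to see that the towers $B_n\to X$ form a F\o lner sequence. They contain every lift to $X_n$ of a simplex of $Z$. For a simplex $\sigma$ of $\Gamma$, give each lift to $X_j$ the weight $1/d_j$. The lifts directly above a given one have total weight at most its own. Mark the lifts that lie in essential lifts of $\Gamma$. No marked lift lies above another, and their total weight is $\sum_jv_j(\Gamma)$. By \eqref{most}, the lifts to $X_n$ that lie above no marked lift have total weight $o(1)$. All the others lie in $B_n$. Lemma \ref{closure}(2) now applies.
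\end{proof}

\subsection{The choice of a cover}

Let $X=Z\cup\Gamma$ be an attachment that is not visible. Let $R_1,\dots,R_k$ be the components of $R$.

\begin{lemma}\label{choice}
There is a nonempty union $F$ of components of $R$ with the following property. Glue $Z$ and $\Gamma$ along $R\setminus F$ only, and call the result $U$. Then $H_2(U,F)=0$, where $F$ is regarded as a subset of $\Gamma$.
\end{lemma}

\begin{proof}
We have $H_2(\Gamma)=H_2(Z)=0$, since these are subpolyhedra of $X$. By the Mayer--Vietoris sequence, the map
$$(a,b)\colon H_1(R)\to H_1(\Gamma)\oplus H_1(Z)$$
induced by the inclusions is injective. Its image contains $H_1(\Gamma)\oplus0$, because the attachment is not visible. It is therefore an isomorphism onto $H_1(\Gamma)\oplus\operatorname{im}b$. It follows that
$$\dim\operatorname{im}b=b_1(R)-b_1(\Gamma)=k-1+\chi(\Gamma)-\chi(R)\leq k-1.$$

For $t\in\Q^k$, let $b_t\colon H_1(R)\to\operatorname{im}b$ equal $t_ib$ on $H_1(R_i)$. With respect to fixed bases,
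$$D(t)=\det(a,b_t)$$
is a polynomial of total degree at most $k-1$, and $D(1,\dots,1)\neq0$. Every monomial of $D$ omits a variable, so
$$\sum_{t\in\{0,1\}^k}(-1)^{t_1+\cdots+t_k}D(t)=0.$$
Thus $D(t)\neq0$ for some $t\in\{0,1\}^k$ other than $(1,\dots,1)$. Let $F$ be the union of the $R_i$ with $t_i=0$.

The map $(a,b_t)$ is injective. By the Mayer--Vietoris sequence for $U$, this says that $H_2(U)=0$ and that $H_1(F)\to H_1(U)$ is injective. Hence $H_2(U,F)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Take $F$ and $U$ from Lemma \ref{choice}. A function $U\to[0,1]$ that equals $0$ on $F$ and $1$ on $Z$ descends to a map $h\colon X\to\R/\Z$. The cover $X^h$ is a chain of copies $U_j=Z_j\cup\Gamma_j$ of $U$, in which the copy of $F$ in $\Gamma_{j+1}$ is glued to $Z_j$. Put
$$A_0=Z_0,\qquad A_{j+1}=A_j\cup U_{j+1}=(A_j\sqcup Z_{j+1})\cup\Gamma_{j+1}.$$
By excision $H_2(A_{j+1},A_j)=H_2(U,F)=0$, so $H_2(A_j)=0$ for all $j$.

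If $A_j$ is approximately free, then $A_{j+1}$ is an attachment of $(\Gamma,R)$. Lemma \ref{independent} applies to it with $A=A_j$, since $F$ is nonempty. So every $A_m$ is approximately free. After a translation, $A_m\to X$ is a step of degree $m+2$, in which each simplex of $Z$ or $\Gamma$ has at least $m$ lifts. These steps form a F\o lner sequence, and $X$ is approximately free by Lemma \ref{closure}(2).
\end{proof}

\section{The visible case}\label{Sec-visible}

In this section we apply Lemma \ref{closure} in the following form. If every compact subset of an infinite cyclic cover of $X$ lies in an approximately free subpolyhedron, then $X$ is approximately free.

\subsection{Surfaces}

\begin{lemma}\label{surface}
Let $S$ be a compact connected surface over $G$, with nonempty boundary. If every boundary curve is nontrivial in $G$, then $(S,\partial S)$ is absorbable.
\end{lemma}

\begin{proof}
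The surface is not a disk, so $\chi(S)\leq\chi(\partial S)$. By Theorem \ref{reduction}, it suffices to consider a visible attachment $X=Z\cup S$. Choose $h\colon X\to\R/\Z$ that is not null-homotopic on $S$. Every component of $S^h$ is then noncompact.

Any nonempty finite set of triangles of $S^h$ has an edge that is interior to $S^h$ and lies on only one triangle of the set. So a finite subcomplex of $X^h$ collapses to the union of a compact part of $Z^h$ and a graph. It is approximately free by Lemma \ref{closure}(1) and (4).
\end{proof}

\subsection{Sutured manifolds}

\begin{theorem}\label{sutured}
Let $\Gamma$ be a taut balanced sutured manifold over $G$, such that the fundamental group of each component injects into $G$. Then $(\Gamma,R_+(\Gamma))$ is absorbable.
\end{theorem}

\begin{proof}
If an attachment exists, then $H_2(\Gamma)=0$ by the Mayer--Vietoris sequence, so we assume this. We use induction on $c(\Gamma)$. Attaching a product does not change the homotopy type, which settles the case $c(\Gamma)=1$.

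We shall often perform an attachment in stages. Up to homotopy, each stage adds cells of dimension at most $2$. So $H_2$ vanishes at every stage if it vanishes at the end. In particular, components can be attached one at a time.

Suppose that $\Gamma'$ is obtained by decomposing along incompressible product annuli. Then $\Gamma$ deformation retracts onto $\Gamma'\cup R_+(\Gamma)$, so an attachment of $\Gamma$ is homotopy equivalent to an attachment of $\Gamma'$. By Theorem \ref{Juhasz}(1), we may assume that $\Gamma$ is connected and reduced.

If $\Gamma$ is not horizontally prime, divide it as in Theorem \ref{Juhasz}(2). The dividing surface is incompressible, so both parts are $\pi_1$--injective. Attach first the part containing $R_+(\Gamma)$ and then the other, using the inductive hypothesis for each.

We may now assume that $\Gamma$ is also horizontally prime and is not a product. No component of $R_+=R_+(\Gamma)$ is a disk, so each has nontrivial image in $G$. By Theorem \ref{reduction}, it suffices to treat a visible attachment $X=Z\cup\Gamma$ with $\dim Z\leq2$.

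Choose a class in $H^1(X;\Z)$ that is nonzero on $\Gamma$, and let $\tilde X=\tilde Z\cup\tilde\Gamma$ be the corresponding cover. Apply Theorem \ref{Juhasz}(3) to the dual class of $\Gamma$. We get a groomed surface $S$ and a taut balanced $\Gamma'$ with $c(\Gamma')<c(\Gamma)$. The cover $\tilde\Gamma$ is a chain of copies $\Gamma'_j$. Index them so that $S_-\subset\Gamma'_j$ is glued to $S_+\subset\Gamma'_{j+1}$, and call this surface $S_j$. Up to translation, every compact subset of $\tilde X$ lies in a polyhedron
$$Y=Z'\cup\Gamma'_1\cup\cdots\cup\Gamma'_m,$$
where $Z'\subset\tilde Z$ is compact and contains $\tilde Z\cap\Gamma'_j$ for $1\leq j\leq m$. We show that $Y$ is approximately free, after two checks.

\emph{The components of $\Gamma'$ are $\pi_1$--injective in $\Gamma$.} In \eqref{newR}, the two parts are glued along arcs and along circles that are essential in $\Gamma$. Thus $S_\pm$ is $\pi_1$--injective in $R_\pm(\Gamma')$, and hence in $\Gamma'$ by tautness. So $S$ splits $\pi_1(\Gamma)$ as a graph of groups, whose vertex groups inject.

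\emph{We have $H_2(Y)=0$.} Since $X$ has the homotopy type of a $2$--complex, Lemma \ref{injective} gives $H_2(\tilde X)=0$. It is therefore enough to prove $H_3(\tilde X,Y)=0$. A nonzero relative $3$--cycle would give a compact component $C$ of $\bigcup_{j\leq0}\Gamma'_j$ or of $\bigcup_{j>m}\Gamma'_j$, with boundary in $\tilde R_+\cup S_0$ or in $\tilde R_+\cup S_m$, respectively. Since $C$ misses $\tilde R_-$, it is not a component of $\tilde\Gamma$. So $\partial C$ contains a nonempty union $T$ of components of $S_0$ or of $S_m$, and $C$ lies on the same side of each. Then $\partial T$ lies in $\tilde R_+$ and bounds there. Its projection is a nonempty null-homologous family of closed curves of $S\cap R_+$. This is impossible for a groomed surface.

Now build $Y$ in stages. The polyhedron $Z'$ maps to $Z$, so it is approximately free. Add the components of $S_0$ one at a time. If the whole boundary of a component lies in $\tilde R_+$, its boundary curves are nontrivial in $G$, and Lemma \ref{surface} applies. Any other component collapses onto a graph, keeping its intersection with $Z'$ fixed, and Lemma \ref{closure}(4) applies.

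Finally add $\Gamma'_1,\dots,\Gamma'_m$ in this order. By \eqref{newR}, each is attached along its copy of $R_+(\Gamma')$, up to collars. The inductive hypothesis applies at every stage. So $Y$ is approximately free, and hence so is $X$.
\end{proof}

\section{Cyclic towers for 3-manifolds: the proof}\label{Sec-proof}

The last sentence of Theorem \ref{main} follows from Lemma \ref{unwrap}. We prove approximate freeness in three cases of increasing generality.

Suppose first that $\partial N$ is a torus and $H_2(N)=0$. Choose an incompressible norm-minimizing surface $\Sigma$ dual to a generator of $H^1(N;\Z)$, with coherently oriented boundary and no closed components. Cutting along $\Sigma$ gives a taut balanced sutured manifold $\Gamma$, with $\pi_1$--injective components \cite{Gabai}.

Every compact part of the infinite cyclic cover $\tilde N$ lies in a stack $P$ of consecutive copies of $\Gamma$. We have $H_2(\tilde N)=0$ by Lemma \ref{injective}. We also have $H_3(\tilde N,P)=0$, since every component of $\Gamma$ meets $\partial N$. Hence $H_2(P)=0$. The stack is built from a copy of $\Sigma$, which is homotopy equivalent to a graph, by attaching copies of $\Gamma$ along $R_+(\Gamma)$. By Theorem \ref{sutured}, it is approximately free, and so is $N$.

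Next assume condition (1). We may cut $N$ along compressing disks, since the pieces still satisfy (1) and Lemma \ref{closure} puts them back together. Balls are trivially approximately free. So assume that $\partial N$ is incompressible and contains no sphere.

The intersection pairing between $H_2(N)$ and $H_1(N)$ vanishes. By duality $H_1(\partial N)\to H_1(N)$ is onto, and its kernel $L$ is Lagrangian. Choose a standard symplectic basis of curves on $\partial N$. Every Lagrangian is transverse to some coordinate Lagrangian, so we can select one curve from each dual pair to span a complement of $L$. Attaching handlebodies with these curves as meridians gives a rational homology sphere.

Each handlebody contains a knot whose exterior is irreducible and has incompressible boundary \cite{Myers}. Remove open neighborhoods of these knots. Fill all but one of the new tori with trefoil exteriors, matching the longitude of the trefoil with the meridian of the removed knot. The result $N^+$ is irreducible, has torus boundary, and satisfies $H_2(N^+)=0$. Moreover $\pi_1(N)$ injects into $\pi_1(N^+)$. By the first case and Lemma \ref{closure}(1), the manifold $N$ is approximately free over $\pi_1(N^+)$, and hence over $\pi_1(N)$.

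Finally assume condition (2), and choose an incompressible surface dual to the given cover. Its lifts cut off arbitrarily large compact parts of the cover. Their components are irreducible and satisfy (1). They are approximately free over their own fundamental groups, and hence over $\pi_1(N)$. Lemma \ref{closure} finishes the proof of Theorem \ref{main}.\qed

\section{Application to approximation by $p$--groups}\label{Sec-sofic}

\begin{theorem}\label{sofic}
Let $N$ be as in Theorem \ref{main}, let $p$ be a prime, and write $\pi_1(N)$ as a quotient of a finitely generated free group $E$. There are actions of $E$ on finite sets $\Omega_i$, each factoring through a finite $p$--group, such that for every $w\in E$,
$$\lim_{i\to\infty}\frac{|\operatorname{Fix}_{\Omega_i}(w)|}{|\Omega_i|}=
\begin{cases}1&\text{if $w$ is trivial in $\pi_1(N)$,}\\0&\text{otherwise.}\end{cases}$$
\end{theorem}

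\begin{proof}
Represent the generators of $E$ by based loops. By Theorem \ref{main}, there is a F\o lner sequence of towers in which each word that is nontrivial in $\pi_1(N)$ eventually has no closed lift. By Proposition \ref{extension} with $X=Z=N$, we may assume that the degrees of all steps are powers of $p$.

Consider one tower, with step degrees $m_1,\dots,m_n$. A point above the base point is determined by the integer parts of its heights $s_1,\dots,s_n$. This embeds the fiber in $\Omega=\prod_j\Z/m_j$. Suppose that a generator lifts to level $j-1$ from the point $(x_1,\dots,x_{j-1})$. Then all its lifts to the next infinite cyclic cover change $x_j$ by the same integer $c_j(x_1,\dots,x_{j-1})$. Put $c_j=0$ on the remaining tuples. The formulas
$$x_j\mapsto x_j+c_j(x_1,\dots,x_{j-1}),\qquad j=1,\dots,n,$$
define a permutation of $\Omega$ that extends path lifting. Such permutations form the iterated wreath product of the groups $\Z/m_j$, which is a $p$--group.

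A fixed word lifts as a path from all but $o(|\Omega|)$ points. If it is trivial in $\pi_1(N)$, a disk that it bounds also lifts from all but $o(|\Omega|)$ points. If it is nontrivial, then eventually none of its lifts is closed.
\end{proof}

\section{Application to virtual representations}\label{Sec-reps}

The exterior of a ribbon concordance is obtained from the exterior $N$ of the smaller knot by attaching $1$--handles and $2$--handles, without changing homology \cite{Gordon}. Up to homotopy, it is therefore a complex $X$ of the following kind.

\begin{theorem}\label{reps}
Let $N$ be as in Theorem \ref{main}. Let $X$ be a finite simplicial complex containing $N$ as a subcomplex, whose other simplices have dimension at most $2$, with $H_2(X,N)=0$. Let $N_0\to N$ be a finite cover, and let $\rho\colon\pi_1(N_0)\to\SL(r,\C)$ be a representation.

Then there is a F\o lner sequence of towers $X'\to X$ such that the preimage $N'$ of $N$ lifts to $N_0$, and the flat bundle induced by $\rho$ on $N'$ extends to a flat $\SL(r,\C)$--bundle on $X'$.
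\end{theorem}

\begin{proof}
The matrix entries of $\rho$ generate a finitely generated field $K$. By Cassels \cite{Cassels}, there are infinitely many primes $p$ for which $K$ embeds in $\Q_p$ so that $\rho$ takes values in $\SL(r,\Z_p)$. Choose one with $H_2(X,N;\F_p)=0$. After replacing $N_0$ by a finite cover, we may assume that $\rho$ takes values in the pro-$p$ group
$$P=\ker\bigl(\SL(r,\Z_p)\to\SL(r,\F_p)\bigr).$$

By Theorem \ref{main} and Proposition \ref{extension}, there is a F\o lner sequence of towers $X'\to X$ such that $N'$ lifts to $N_0$ and $H_2(X',N';\F_p)=0$. Triangulate $(X',N')$. Describe the flat bundle on $N'$ by a simplicial $1$--cocycle with values in the image of $\rho$.

We extend this cocycle by the usual obstruction argument, as in \cite{Stallings}. The group $P$ is an inverse limit of finite groups, starting from the trivial group, each a central extension of the previous one by $\F_p$. At each stage, the obstruction to lifting the cocycle on $X'$, with its prescribed values on $N'$, lies in $H^2(X',N';\F_p)=0$. In the limit we obtain a $P$--valued cocycle on $X'$.

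Its finitely many entries generate a finitely generated extension of $K$ inside $\Q_p$. The original inclusion of $K$ in $\C$ extends to this field. Applying that embedding to the cocycle gives the required flat bundle.
\end{proof}

\begin{thebibliography}{DLSW17}

\bibitem[Ago08]{Agol} I.~Agol, \textit{Criteria for virtual fibering}, J.~Topol.~\textbf{1} (2008), 269--284.

\bibitem[Ago13]{AgolVH} I.~Agol, \textit{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc.~Math.~\textbf{18} (2013), 1045--1087.

\bibitem[Cas76]{Cassels} J.~W.~S.~Cassels, \textit{An embedding theorem for fields}, Bull.~Austral.~Math.~Soc.~\textbf{14} (1976), 193--198.

\bibitem[DLSW17]{DLSW} P.~Derbez, Y.~Liu, H.~Sun and S.~Wang, \textit{Positive simplicial volume implies virtually positive Seifert volume for 3-manifolds}, Geom.~Topol.~\textbf{21} (2017), 3159--3190.

\bibitem[DLW20]{DLW} P.~Derbez, Y.~Liu and S.~Wang, \textit{Volume of Seifert representations for graph manifolds and their finite covers}, arXiv:2006.14770.

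\bibitem[FL19]{FL} S.~Friedl and W.~L\"uck, \textit{$L^2$-Euler characteristics and the Thurston norm}, Proc.~London Math.~Soc.~\textbf{118} (2019), 857--900.

\bibitem[Gab83]{Gabai} D.~Gabai, \textit{Foliations and the topology of 3-manifolds}, J.~Differential Geom.~\textbf{18} (1983), 445--503.

\bibitem[GR62]{GR} M.~Gerstenhaber and O.~S.~Rothaus, \textit{The solution of sets of equations in groups}, Proc.~Nat.~Acad.~Sci.~U.S.A.~\textbf{48} (1962), 1531--1533.

\bibitem[Gor81]{Gordon} C.~McA.~Gordon, \textit{Ribbon concordance of knots in the 3-sphere}, Math.~Ann.~\textbf{257} (1981), 157--170.

\bibitem[How81]{Howie} J.~Howie, \textit{On pairs of 2-complexes and systems of equations over groups}, J.~Reine Angew.~Math.~\textbf{324} (1981), 165--174.

\bibitem[Juh08]{Juh08} A.~Juh\'asz, \textit{Floer homology and surface decompositions}, Geom.~Topol.~\textbf{12} (2008), 299--350.

\bibitem[Juh10]{Juh10} A.~Juh\'asz, \textit{The sutured Floer homology polytope and taut depth-one foliations}, Geom.~Topol.~\textbf{14} (2010), 1303--1354.

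\bibitem[Mil68]{Milnor} J.~Milnor, \textit{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, Boston, 1968, 115--133.

\bibitem[Mye82]{Myers} R.~Myers, \textit{Simple knots in compact, orientable 3-manifolds}, Trans.~Amer.~Math.~Soc.~\textbf{273} (1982), 75--91.

\bibitem[NST18]{NST} N.~Nikolov, J.~Schneider and A.~Thom, \textit{Some remarks on finitarily approximable groups}, J.~\'Ec.~polytech.~Math.~\textbf{5} (2018), 239--258.

\bibitem[San26]{SP} P.~S\'anchez-Peralta, \textit{Simon's knot genus problem and Lewin 3-manifold groups}, arXiv:2603.26580.

\bibitem[Sta65]{Stallings} J.~Stallings, \textit{Homology and central series of groups}, J.~Algebra \textbf{2} (1965), 170--181.

\bibitem[Wis21]{Wise} D.~T.~Wise, \textit{The Structure of Groups with a Quasiconvex Hierarchy}, Ann.~of Math.~Studies, vol.~209, Princeton University Press, 2021.

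\end{thebibliography}
\end{document}
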